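\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\X}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ps}{\mathcal P_s}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\osc}{\operatorname{osc}}

\title[Splitting Gibbs measures up to the reconstruction threshold]{Gibbs conditioning, Glauber dynamics and splitting Gibbs measures up to the reconstruction threshold}
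\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When i.i.d.\ marks on a random $\kappa$-regular graph are conditioned on an atypical consensus, they converge locally to a Markov chain indexed by the tree $T^\kappa$. We ask when such a chain can be produced on a \emph{given} finite graph, and show that non-reconstruction suffices, for every finite alphabet and every reversible transition matrix. On any sequence of $\kappa$-regular graphs converging locally to $T^\kappa$, a linear number of Glauber updates, with a suitable schedule of nearest-neighbor potentials, generates the chain to any prescribed local accuracy, with entropy at least the Bethe entropy up to a small error. In particular, every non-reconstructible chain is a weak limit of factors of i.i.d. If the matrix is also positive and strictly below the Kesten--Stigum bound, then the chain has the same large deviation rate on every such sequence of graphs. For systems such as the antiferromagnetic Potts model, ordinary simulated annealing succeeds up to the reconstruction threshold, as the cavity method predicts. As a by-product, $\kappa$-regular graphs of large girth have independence ratio at least $(\log\kappa+(1-o(1))\log\log\kappa)/\kappa$. The proofs combine an entropy balance with a nonlinear $\ell^2$ stability estimate for the cavity equations.
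\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and discussion of results}

A Gibbs conditioning principle describes how a rare event is most likely to occur. Chen, Lee, Ramanan and Yasodharan \cite{CLRY} established one for i.i.d.\ marks on a random $\kappa$-regular graph. Given an atypical value of a sum over edges, the marked graph looks locally like a translation-invariant splitting (TIS) Gibbs measure on the regular tree $T^\kappa$, that is, a tree-indexed Markov chain. This statement is annealed: the conditioning acts on the graph as well as on the marks. To return to the finite graph, \cite{CLRY} proposes a posterior model, justifies it for low consensus under Gibbs uniqueness, and suggests that it remains valid well beyond uniqueness. Behind this lies the following question:
\begin{quote}
which Markov chains on $T^\kappa$ can be realized on a fixed locally tree-like graph, at what exponential cost, and can a local mechanism realize them?
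\end{quote}

The cavity method predicts that the relevant threshold is \emph{reconstruction}, the point at which distant spins begin to carry information about the root. Up to that point, slowly cooled Glauber dynamics should stay in equilibrium \cite{MM,KMRSZ}. Rigorous links between reconstruction and dynamics \cite{BKMP,MS} concern relaxation in equilibrium, and do not show that equilibrium can be reached. Results on reaching it beyond uniqueness have been specific to the model. Examples are rapid mixing for the hard-core model at fugacity $O(\kappa^{-1/2})$ on random regular graphs \cite{CCCYZ}, whereas reconstruction starts only at fugacity $(\log\kappa)^{2+o(1)}$, and annealing for spherical spin glasses \cite{HMRW}; see also \cite{CWZ} on zero-freeness. In models with a discontinuous transition, diffusion-based and autoregressive samplers are predicted to fail before the reconstruction threshold \cite{GDKZ}.

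Our first main result (Theorem \ref{thm:sample}) shows that every non-reconstructible chain is generated, to any local accuracy and with essentially its full entropy, by running Glauber dynamics for a bounded time from an i.i.d.\ start. The schedule of potentials does not depend on the graph, and hard constraints are allowed. Hence every such chain is a weak limit of factors of i.i.d. The problem of which chains arise from i.i.d.\ labels is discussed by Lyons \cite{Lyo}. For the zero-field Ising chain and large $\kappa$, Nam, Sly and Zhang \cite{NSZ} construct an exact factor within a constant multiple of the threshold, and we claim no novelty for that particular chain.

Our second result (Theorem \ref{thm:rate}) shows that, strictly inside the non-reconstruction regime, the annealed rate used in \cite{CLRY} is the true rate on \emph{every} locally tree-like sequence. No expansion or randomness is assumed. Graph-independent entropy formulas of this kind were known under strong spatial mixing \cite{AP}, and for Ising models under a spectral condition \cite{MR}. For random graphs, see \cite{CEJKK,Shr2,GPY}. Our third result (Theorem \ref{thm:anneal}) proves the prediction about simulated annealing whenever the TIS Gibbs measure is unique along the cooling path. Combined with known bounds on reconstruction thresholds, the results also give a second-order gain over the classical bounds for independent sets and colorings (Corollary \ref{cor:comb}).

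The main step of the proof is a rigidity statement (Proposition \ref{prop:rigid}). Near a strictly non-reconstructible chain, every invariant Gibbs measure that can be realized on a random regular graph has deterministic cavity messages. Non-reconstruction first shows that the messages are nearly constant in $L^2$. The Kesten--Stigum condition then rules out small fluctuations spread over the whole graph, a nonlinear version of the linear stability in \cite{JM}. The remaining possibility is a sparse set of large messages that sustain each other. We exclude it using the fact that sparse sets in a random graph are almost forests, together with a global $\ell^2$ inequality for the cavity equations on a tree (Lemma \ref{lem:tree}).

\subsection{An entropy balance that does not depend on the graph}

Entropy is a global quantity, but the heat absorbed by Glauber dynamics is a local one. The entropy gained is at least the heat plus a dissipation term, which vanishes only at Gibbs measures. This use of entropy production goes back to Holley \cite{Hol}; see \cite{Shr1,LMRRW} for versions on general graphs. On a random regular graph the entropy is also bounded from above, by the large deviation principle of \cite{RY}. A slow schedule therefore keeps the system close to some Gibbs measure most of the time, and rigidity identifies that measure. Since local statistics are the same on all locally tree-like graphs, the conclusion transfers to each of them. Cooling then bounds the entropy from below, and heating bounds it from above.

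\subsection{Outline}

Section \ref{sec:results} states the results. Section \ref{sec:entropy} collects the entropy inequalities, and Section \ref{sec:rigid} proves rigidity. In Section \ref{sec:track} we show that slow dynamics follows a path of TIS Gibbs measures, and deduce the three theorems. Section \ref{sec:cor} proves the corollaries. Two standard lemmas are proved in the appendices.

\subsection{Common notation and terminology}

Fix $\kappa\ge3$, put $d=\kappa-1$, and let $\X$ be a finite set. Let $\Ps$ be the set of symmetric probability measures on $\X^2$, and let $\pi^o$ be the marginal of $\pi\in\Ps$. We call $\pi$ \emph{positive} if all its entries are positive. A \emph{potential} is a symmetric matrix $u\in\R^{\X\times\X}$. Matrices carry the Euclidean inner product and norm. Shannon entropy is denoted by $H(\cdot)$ and relative entropy by $H(\cdot\|\cdot)$.

The root of $T^\kappa$ is $o$, and $T_r$ is the ball of radius $r$ around it. Let $\I$ be the compact set of automorphism-invariant probability measures on $\X^{T^\kappa}$, and let $\pi_\rho$ be the edge marginal of $\rho\in\I$. For a $\kappa$-regular graph $G$ on $n$ vertices and $\sigma\in\X^G$, let $U(G,\sigma)$ be the law of the marked component of a uniformly chosen root. It lies in the compact metrizable space of probability measures on rooted marked graphs of degree at most $\kappa$, with the local weak topology. We regard $\I$ as a subset of this space, and take neighborhoods in this space.

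We write $G_n\to T^\kappa$ if $G_n$ is a $\kappa$-regular graph on $n$ vertices, $n$ ranges over an infinite set, and for each $r$ all but $o(n)$ balls of radius $r$ are trees. Random configurations $\sigma^n\in\X^{G_n}$ \emph{model} $\rho\in\I$ if $U(G_n,\sigma^n)\to\rho$ in probability.

\section{Main results: How splitting Gibbs measures are realized}\label{sec:results}

\subsection{Markov chains and Glauber dynamics}

For $\pi\in\Ps$, let $\rho^\pi\in\I$ be the Markov chain on $T^\kappa$ with edge marginal $\pi$. When discussing a single chain we discard unused letters, so that $\pi^o$ has full support. The transition matrix is $P(x,y)=\pi(x,y)/\pi^o(x)$, and $\lambda(\pi)$ denotes its norm on mean-zero functions in $L^2(\pi^o)$. The \emph{Bethe entropy} of $\pi$, and its rate for marks with a law $\nu$ of full support, are
\[
\Sigma(\pi):=\frac\kappa2H(\pi)-dH(\pi^o),\qquad J^\nu(\pi):=-\Sigma(\pi)-\sum_x\pi^o(x)\log\nu(x).
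\]
The functional $J^\nu$ is the objective of the edge optimization problem in \cite{CLRY}.

\begin{definition}[Non-reconstruction]
We call $\pi$ \emph{non-reconstructible} if, under $\rho^\pi$, the conditional law of $\sigma_o$ given the spins at distance $r$ converges in probability to $\pi^o$ as $r\to\infty$. We call it \emph{strictly non-reconstructible} if, in addition, $\pi$ is positive and $d\lambda(\pi)^2<1$.
\end{definition}

By the Kesten--Stigum bound, non-reconstruction implies $d\lambda(\pi)^2\le1$ (see \cite{MP}). The converse fails for many chains.

A potential $u$ gives a configuration the weight $\exp\sum_{vw\in E}u(\sigma_v,\sigma_w)$. On a regular graph, external fields can be absorbed into $u$. For positive $\pi$, set
\begin{equation}\label{eq:upi}
u_\pi(x,y):=\log\pi(x,y)-\frac d\kappa\big(\log\pi^o(x)+\log\pi^o(y)\big).
\end{equation}
The marginal of $\rho^\pi$ on a finite subtree $\mathcal T$ is then
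\begin{equation}\label{eq:marg}
\prod_{vw\in E(\mathcal T)}e^{u_\pi(\sigma_v,\sigma_w)}\prod_{v\in\mathcal T}\pi^o(\sigma_v)^{1-\deg_{\mathcal T}(v)/\kappa}.
\end{equation}
The TIS Gibbs measures for $u$ are the chains $\rho^\pi$ with $\pi$ positive and $u-u_\pi$ constant. Differentiation shows that the gradient of $\Sigma$ along $\Ps$ at a positive $\pi$ is $-\frac\kappa2u_\pi$.

\begin{definition}[Glauber dynamics with a schedule]
Let $\gamma^u_v$ be the kernel that resamples $\sigma_v$ with probabilities proportional to $\exp\sum_{w\sim v}u(\cdot,\sigma_w)$. A \emph{schedule} consists of a step length $\tau>0$ and potentials $u^{(0)},\dots,u^{(N-1)}$. Put $T=N\tau$, and $u(s)=u^{(j)}$ for $s\in[j\tau,(j+1)\tau)$. Each vertex $v$ carries an independent Poisson clock of rate one, and $\gamma_v^{u(s)}$ is applied if the clock rings at time $s$. We write $\sigma^n(s)$ for the configuration on $G_n$, $\rho(s)$ for the law of the dynamics on $T^\kappa$, and $p(s):=\pi_{\rho(s)}$.
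\end{definition}

The dynamics makes $Tn$ updates on average, and $\sigma^n(s)$ models $\rho(s)$ whenever $\sigma^n(0)$ models $\rho(0)$ (Lemma \ref{lem:local}). If the initial spins are i.i.d., then $\rho(T)$ is a \emph{factor of i.i.d.}, meaning an equivariant measurable image of i.i.d.\ vertex labels.

\subsection{Results for general spin systems}

\begin{theorem}[Local sampling up to the reconstruction threshold]\label{thm:sample}
Let $\pi\in\Ps$ be non-reconstructible, let $\cO$ be a neighborhood of $\rho^\pi$, and let $\eps>0$. There is a schedule such that the dynamics started from i.i.d.\ spins with law $\pi^o$ satisfies $\rho(T)\in\cO$ and, for every sequence $G_n\to T^\kappa$,
\[
\liminf_{n\to\infty}\frac1nH(\sigma^n(T))\ge\Sigma(\pi)-\eps .
\]
In particular, $\rho^\pi$ is a weak limit of factors of i.i.d.
\end{theorem}

\begin{remark}[Sharpness]
Correlations at distance $k$ of a factor of i.i.d.\ are at most $(k+1)d^{-k/2}$ \cite{BSV}. So a chain with $d\lambda^2>1$ is not a weak limit of such factors, and Theorem \ref{thm:sample} gives the exact threshold whenever the Kesten--Stigum bound is tight for reconstruction. This is the case for the three-state Potts chain at large degree \cite{Sly11}, and for the ferromagnetic four-state Potts chain at every degree \cite{OAI}.
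\end{remark}

\begin{theorem}[The rate does not depend on the graph]\label{thm:rate}
Let $G_n\to T^\kappa$ be deterministic, let $X^n$ be i.i.d.\ marks with law $\nu$, and put $U_n=U(G_n,X^n)$. If $\pi$ is non-reconstructible, then for every neighborhood $\cO$ of $\rho^\pi$,
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}\frac1n\log\Prob(U_n\in\cO)\ge-J^\nu(\pi).
\end{equation}
If $\pi$ is strictly non-reconstructible, then also
\begin{equation}\label{eq:upper}
\inf_{\cO}\,\limsup_{n\to\infty}\frac1n\log\Prob(U_n\in\cO)=-J^\nu(\pi),
\end{equation}
where the infimum is over neighborhoods of $\rho^\pi$.
\end{theorem}

The schedule in Theorem \ref{thm:sample} is tuned so that it can follow even an unstable fixed point of the cavity map. When the fixed point is unique, no tuning is needed.

\begin{theorem}[Simulated annealing]\label{thm:anneal}
Let $(u_t)_{t\in[0,1]}$ be a Lipschitz path of potentials with $u_0(x,y)=a(x)+a(y)$. Suppose that each $u_t$ has exactly one TIS Gibbs measure $\rho^{\pi_t}$, and that $\pi_t$ is strictly non-reconstructible. Start from i.i.d.\ spins with law proportional to $e^{\kappa a}$, and use the schedule $u^{(j)}=u_{j/N}$, with $\tau=\tau_N$ such that $N\tau\to\infty$ and $N\tau^2\to0$. Then $\rho(T)\to\rho^{\pi_1}$ as $N\to\infty$, and for every $G_n\to T^\kappa$,
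\[
\liminf_{N\to\infty}\,\liminf_{n\to\infty}\frac1nH(\sigma^n(T))\ge\Sigma(\pi_1).
\]
The hypotheses hold for the antiferromagnetic Potts model $u_t(x,y)=-t\beta\mathbf 1_{\{x=y\}}$, for every $\beta$ below its reconstruction threshold.
\end{theorem}

\subsection{Consequences for random graphs, independent sets and colorings}

\begin{corollary}[Quenched conditioning and sampling]\label{cor:random}
Let $G_n$ be a uniformly random $\kappa$-regular graph.
\begin{enumerate}
\item Let $g$ be a potential and $c\in\R$. Suppose that $J^\nu$ has a unique minimizer $\pi$ on $\{\pi'\in\Ps:\kappa\ip g{\pi'}\ge c\}$, and that $\pi$ is non-reconstructible. Then for every neighborhood $\cO$ of $\rho^\pi$ and all small $\delta>0$,
\[
\Prob\Big(U_n\notin\cO\ \Big|\ G_n,\ \frac1n\sum_v\sum_{w\sim v}g(X^n_v,X^n_w)\ge c-\delta\Big)\to0\quad\text{in probability.}
\]
\item Let $u$ be a potential. Suppose that $\Sigma+\frac\kappa2\ip u\cdot$ has a unique maximizer $\pi$, and that $\pi$ is non-reconstructible. Then a sample from the Gibbs measure $\Gamma_n$ on $G_n$ satisfies $U(G_n,\sigma)\to\rho^\pi$ in probability. Moreover, for every $\eps>0$ there is a schedule such that, from an i.i.d.\ start, $H(\mathrm{Law}(\sigma^n(T)\mid G_n)\,\|\,\Gamma_n)\le\eps n$ with probability tending to one.
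\end{enumerate}
\end{corollary}

For the antiferromagnetic Ising model in any field, part (2) justifies the posterior model of \cite{CLRY} throughout the non-reconstruction regime. The local limit in (2) is known by other methods for several classes of models; see \cite{CEJKK,GPY,Shr2}. Our contribution to (2) is its generality and the sampling statement.

\begin{corollary}[Independent sets and colorings]\label{cor:comb}
There is a constant $C$ such that the following holds for all large $\kappa$.
\begin{enumerate}
\item Every $\kappa$-regular graph on $n$ vertices whose girth is large enough, in terms of $\kappa$, has an independent set of size at least
\[
\frac{\log\kappa+\log\log\kappa-\log\log\log\kappa-C}{\kappa}\,n .
\]
A random independent set of this expected size is produced with $O(n)$ expected updates.
\item With probability tending to one, a random $\kappa$-regular graph is properly colored in linear time with at most $\kappa/(\log\kappa+0.3)$ colors.
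\end{enumerate}
\end{corollary}

For comparison, Shearer's bound \cite{She} and the greedy algorithm \cite{LW} give $(\log\kappa+O(1))n/\kappa$ in (1), and local algorithms cannot improve the leading term \cite{RV}. In (2), greedy list coloring of sparse random graphs \cite{AM} uses $\kappa/(\log\kappa-\log\log\kappa+O(1))$ colors. To our knowledge the gain of $\log\log\kappa$ is new in both cases.

\begin{remark}[What is not proved]
The approximations above are local, or in relative entropy per vertex. We do not obtain mixing in total variation, an exact factor of i.i.d., or an explicit bound on $T$. We also leave open whether a reconstructible chain with $d\lambda^2\le1$ can be a weak limit of factors of i.i.d.
\end{remark}

\section{From Glauber dynamics to entropy inequalities}\label{sec:entropy}

\subsection{The annealed entropy and a reference sequence of graphs}

We use the large deviation principle of \cite[Theorem 4.13]{RY} with uniform marks, together with the minimization of its rate function over a given edge marginal in \cite[Section 3]{CLRY}. Below, $f$ is $\log|\X|$ minus the rate function. It is the analog of Bowen's $f$-invariant \cite{Bow}.

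\begin{theorem}[Annealed entropy \cite{RY,CLRY}]\label{thm:ldp}
Let $G_n$ be a uniformly random $\kappa$-regular graph. There is an upper semicontinuous function $f$ such that, for every closed set $\mathcal C$,
\[
\limsup_{n\to\infty}\frac1n\log\E\,\#\{\sigma:U(G_n,\sigma)\in\mathcal C\}\le\sup_{\mathcal C}f .
\]
If $f(\rho)>-\infty$, then $\rho$ is supported on marked copies of $T^\kappa$, its edge marginal is symmetric, and $f(\rho)\le\Sigma(\pi_\rho)$, with equality only if $\rho=\rho^{\pi_\rho}$.
\end{theorem}

\begin{lemma}[Reference graphs]\label{lem:ref}
There are $\kappa$-regular graphs $G_n^*$, for large even $n$, with the following properties.
\begin{enumerate}
\item[(G1)] The girth of $G_n^*$ tends to infinity.
\item[(G2)] The adjacency matrix has norm at most $2\sqrt d+o(1)$ on vectors with sum zero.
\item[(G3)] For every $\eps>0$ there is $\alpha>0$ such that, for all large $n$, every set $W$ of at most $\alpha n$ vertices spans at most $(1+\eps)|W|$ edges.
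\item[(G4)] If $\sigma^n$ models $\rho$ on $G_n^*$, then $\limsup_nH(\sigma^n)/n\le f(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a random regular graph, the bound in (G2) holds with high probability, with any fixed error, by Friedman's theorem \cite{Fri}. So does (G3) for each fixed $\eps$: in the configuration model, the expected number of violating sets of size $k\le\alpha n$ is at most $(C(k/n)^\eps)^k$. Take a countable base of balls. For each of their closures $\mathcal C$ and each rational $a>\sup_{\mathcal C}f$, Markov's inequality gives $\#\{\sigma:U(G_n,\sigma)\in\mathcal C\}\le e^{an}$ with high probability. Finally, for each fixed $g$ the girth exceeds $g$ with probability bounded away from zero \cite{Wor}. A diagonal argument gives a sequence that satisfies each of these countably many conditions for all large $n$.

To check (G4), let $a>f(\rho)$ be rational. By upper semicontinuity, some $\mathcal C$ as above contains $\rho$ in its interior and has $\sup_{\mathcal C}f<a$. Since $\sigma^n$ lies in a set of size at most $e^{an}$ with probability tending to one, $H(\sigma^n)\le an+o(n)$.
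\end{proof}

Let $\M$ be the set of $\rho\in\I$ that are modeled on $G_n^*$. Each $\rho\in\M$ is modeled by deterministic configurations, and a diagonal argument shows that $\M$ is closed, hence compact.

\subsection{The entropy balance}

The next lemma is proved in Appendix \ref{app:local}.

\begin{lemma}[Locality of the dynamics]\label{lem:local}
Fix a schedule and $G_n\to T^\kappa$. If $\sigma^n(0)$ models $\rho(0)\in\I$, then $\sigma^n(s)$ models $\rho(s)\in\I$ for all $s\le T$. Moreover, $\|p(s)-p(s')\|\le4|s-s'|$.
\end{lemma}

For $r\ge1$, let $D_r(\rho,u)$ be the total variation distance between the restrictions of $\rho$ and $\rho\gamma_o^u$ to $T_r$. It is continuous in $(\rho,u)$, nondecreasing in $r$, and Lipschitz in $u$ uniformly in $r$ and $\rho$. If $\rho\in\I$ and $D_r(\rho,u)=0$ for all $r$, then $\rho$ is invariant under every single-site kernel. Since the weights are positive, $\rho$ is then a Gibbs measure for $u$ \cite[Theorem 1.33]{Geo}. Define the \emph{heat}
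\[
Q(s):=-\frac\kappa2\sum_{j=0}^{N-1}\big\langle u^{(j)},\,p(s\wedge(j+1)\tau)-p(s\wedge j\tau)\big\rangle .
\]

\begin{lemma}[Entropy balance]\label{lem:clausius}
In the setting of Lemma \ref{lem:local}, for all $s\le T$ and $r\ge1$,
\[
\liminf_{n\to\infty}\frac{H(\sigma^n(s))-H(\sigma^n(0))}{n}\ge Q(s)+2\int_0^sD_r(\rho(s'),u(s'))^2\,ds'.
\]
\end{lemma}

\begin{proof}
Consider one step of the schedule, with potential $u$. Let $\Gamma$ be the Gibbs measure on $G_n$, and let $m$ be the law of $\sigma^n(s)$, which has full support for $s>0$. The ratio $m\gamma_v^u/\Gamma$ does not depend on $\sigma_v$. Together with Pinsker's inequality, this gives
\[
-\frac{d}{ds}H(m\|\Gamma)=\sum_v\Big\langle m-m\gamma_v^u,\log\frac{m}{m\gamma_v^u}\Big\rangle\ge\sum_vH(m\|m\gamma^u_v)\ge2\sum_v\|m-m\gamma_v^u\|_{TV}^2 .
\]
Keep only those $v$ whose $r$-ball is a tree, restrict both measures to that ball, and identify it with $T_r$ by a uniformly random isomorphism. By convexity and Lemma \ref{lem:local}, the right side is at least $2n(D_r(\rho(s),u)^2-o(1))$. On the other hand,
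\[
-H(m\|\Gamma)=H(m)+n\Big(\frac\kappa2\ip u{p(s)}+o(1)\Big)-\log Z,
\]
where $Z$ is the partition function. Integrate in time, apply Fatou's lemma, and sum over the steps.
\end{proof}

\section{Rigidity of non-reconstructible Gibbs measures}\label{sec:rigid}

Throughout this section, $\pi_*$ is strictly non-reconstructible and $u_*=u_{\pi_*}$. Our aim is the following result.

\begin{proposition}[Rigidity]\label{prop:rigid}
There are $\delta>0$ and a neighborhood $\cO$ of $\rho^{\pi_*}$ with the following property. If $\|u-u_*\|\le\delta$ and $\rho\in\M\cap\cO$ is a Gibbs measure for $u$, then $\pi_\rho$ is positive and $u-u_{\pi_\rho}$ is constant.
\end{proposition}

\subsection{The cavity equations}

Let $V$ be $\R^\X$ modulo constants, with the Euclidean norm $|z|^2=\operatorname{Var}_{\pi_*^o}(z)$. With $\osc z=\max z-\min z$, there is $c_0>0$ such that $c_0\osc z\le|z|\le\osc z$. Define $\varphi_u:V\to V$ by
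\[
\varphi_u(h)(x):=\log\sum_ye^{u(x,y)+h(y)} .
\]
We say that a directed edge $(v'\to v)$ \emph{feeds} $(v\to w)$ if $v'\neq w$. For a function $z$ on directed edges, let $(Bz)_e$ be the sum of $z_{e'}$ over the $d$ edges $e'$ that feed $e$. Maps of $V$ act on such functions edge by edge. The cavity equations are $h=B\varphi_u(h)$.

By \eqref{eq:upi}, $h_*:=\frac d\kappa\log\pi_*^o$ satisfies $h_*=d\varphi_{u_*}(h_*)$. The derivative of $\varphi_u$ at $h$ is the stochastic matrix with entries proportional to $e^{u(x,y)+h(y)}$. At $(u_*,h_*)$ it is the transition matrix of $\pi_*$, whose norm on $V$ is $\lambda(\pi_*)$.

Fix $\lambda_1$ with $\lambda(\pi_*)<\lambda_1<d^{-1/2}$. For $\bar h\in V$, put
\[
F(z):=\varphi_u(\bar h+z)-\varphi_u(\bar h),\qquad\Lambda:=DF(0).
\]
There are constants $M<\infty$, $\theta<1$ and $\eta_0>0$ such that, for all $(u,\bar h)$ in a neighborhood $\mathcal N$ of $(u_*,h_*)$:
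\begin{enumerate}
\item[(F1)] $|F|\le M$, $F$ is $M$-Lipschitz, and $|F(z)-\Lambda z|\le M|z|^2$ for all $z$;
\item[(F2)] $\osc F(z)\le\theta\osc z$ for all $z$;
\item[(F3)] $\|\Lambda\|\le\lambda_1$, and $|F(z)|\le\lambda_1|z|$ whenever $|z|\le\eta_0$.
\end{enumerate}
Indeed, (F1) holds because $\osc\varphi_u(h)\le2\max|u|$ and the first two derivatives of $\varphi_u$ are bounded. For (F2), the ratio of corresponding entries in any two rows of the derivative is at least $e^{-4\max|u|}$, so the rows are within total variation distance $1-e^{-4\max|u|}$. Property (F3) follows by continuity. Constants in the rest of this section are uniform over $\mathcal N$.

The following estimate is proved in Appendix \ref{app:nb}.

\begin{lemma}[Powers of $B$]\label{lem:nb}
For every $\varrho>\sqrt d$ there is $C$ such that $\|B^kz\|_2\le C\varrho^k\|z\|_2$ for all $k\ge0$, in each of the following cases: $z$ is square summable on the directed edges of $T^\kappa$; or $z$ has sum zero on the directed edges of $G_n^*$, and $n$ is large.
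\end{lemma}

We fix $\varrho>\sqrt d$ such that $\varrho\lambda_1<1$.

\subsection{A nonlinear inequality on the tree}

No smallness assumption is made in the next lemma.

\begin{lemma}[Finitely supported messages are controlled by their residual]\label{lem:tree}
There is $C_1$ such that every finitely supported $V$-valued function $z$ on the directed edges of $T^\kappa$ satisfies
\[
\|z\|_2\le C_1\|b\|_2,\qquad\text{where } b:=z-BF(z).
\]
\end{lemma}

\begin{proof}
Choose $\eta_1\in(0,\eta_0]$ and then an integer $\ell\ge1$ such that
\begin{equation}\label{eq:ell}
\frac{2}{c_0}\Big(\theta^\ell(dM+\eta_1)+\frac{\eta_1}{1-\theta}\Big)\le\eta_0 .
\end{equation}
Let $Y:=\sum_{k\ge0}\lambda_1^kB^k|b|$. Then $Y=|b|+\lambda_1BY$, and $\|Y\|_2\le C\|b\|_2$ by Lemma \ref{lem:nb}. The set $\mathcal S:=\{e:Y_e>\eta_1\}$ therefore has size at most $C\|b\|_2^2$.

\emph{Step 1: Clean edges.} The \emph{past} of $e$ consists of $e$ and all edges from which $e$ is reached by repeated feeding. The \emph{depth} of an edge in this past is the number of feeding steps needed. Call $e$ \emph{clean} if its past does not meet $\mathcal S$. We claim that $|z_e|\le Y_e$ for clean $e$. This is clear if the past of $e$ misses the support of $z$. Otherwise we induct on the largest depth at which it meets the support. The edges $e'$ that feed $e$ are clean, so $|z_{e'}|\le Y_{e'}\le\eta_0$. Hence (F3) gives $|z_e|\le|b_e|+\lambda_1(BY)_e=Y_e$.

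\emph{Step 2: Counting large messages.} Consider the smallest subtree containing the tails of all edges in $\mathcal S$. Call a vertex \emph{special} if it is such a tail, or if it has degree at least three in this subtree. There are at most $2|\mathcal S|$ special vertices.

Suppose that no special vertex lies within distance $\ell$ of the tail of $e$. We claim that $|z_e|\le\eta_0$. By Step 1 we may assume that $e$ is not clean. For each $k\le\ell$, no edge of depth $k$ in the past of $e$ belongs to $\mathcal S$. Moreover, at most two edges of depth $k$ are not clean. Indeed, three such edges would have disjoint pasts, each containing an edge of $\mathcal S$. The median of the three tails would then be a special vertex within distance $k$ of the tail of $e$.

Let $m_k$ be the sum of $\osc z_{e'}$ over the edges $e'$ of depth $k$ that are not clean. For such an edge, write $z_{e'}=b_{e'}+\sum_{e''}F(z_{e''})$, summing over the edges that feed it. By Step 1 and (F3), $b_{e'}$ and the clean terms have total norm at most $Y_{e'}\le\eta_1$. Applying (F2) to the other terms, and (F1) at depth $\ell$, we obtain
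\[
m_k\le\theta m_{k+1}+\frac{2\eta_1}{c_0}\quad(k<\ell),\qquad m_\ell\le\frac{2(dM+\eta_1)}{c_0}.
\]
By \eqref{eq:ell}, $|z_e|\le m_0\le\eta_0$, as claimed. It follows that $\mathcal L:=\{e:|z_e|>\eta_0\}$ has size at most $C|\mathcal S|\le C\|b\|_2^2$.

\emph{Step 3: Conclusion.} By (F1) and (F3), $|z|\le\lambda_1B|z|+|b|+MB\mathbf 1_{\mathcal L}$ pointwise. Iterating this inequality and using Lemma \ref{lem:nb} gives $\|z\|_2\le C(\|b\|_2+|\mathcal L|^{1/2})\le C_1\|b\|_2$.
\end{proof}

\subsection{Stability on the reference graphs}

For functions on the directed edges of $G_n^*$, let $\|\cdot\|$ be the root mean square norm, and let $\Pi$ be the operator that subtracts the average. Every row and every column of $B$ sums to $d$. Hence $\|B\|\le d$, and $B$ commutes with $\Pi$.

\begin{lemma}[Approximate solutions near $h_*$ are almost constant]\label{lem:graph}
There are $\delta_1>0$ and $C_2$ such that the following holds for all large $n$. If $\|u-u_*\|\le\delta_1$, and $h$ is a $V$-valued function on the directed edges of $G_n^*$ with $\|h-h_*\|\le\delta_1$, then
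\[
\|\Pi h\|\le C_2\|h-B\varphi_u(h)\| .
\]
\end{lemma}

\begin{proof}
Let $\bar h$ be the average of $h$. For small $\delta_1$ we have $(u,\bar h)\in\mathcal N$. Put
\[
z:=\Pi h,\qquad\zeta:=\|z\|\le\delta_1,\qquad b:=z-BF(z),\qquad R:=F(z)-\Lambda z .
\]
Then $\Pi b=\Pi(h-B\varphi_u(h))$. The average of $b$ is $-d$ times the average of $R$, which has norm at most $M\zeta^2$. Thus $\|b\|\le\|h-B\varphi_u(h)\|+dM\zeta^2$, and it suffices to prove that $\zeta\le C\|b\|$ when $\delta_1$ is small.

Fix $\eps\in(0,1)$, to be chosen at the end. Below, constants denoted by $C$ do not depend on $\eps$, while those denoted by $C_\eps$ may.

\emph{Step 1: Most of $z$ lives on a small set.} We have $z=B\Lambda z+B\Pi R+\Pi b$. Iterating $L$ times,
\[
z=(B\Lambda)^Lz+\sum_{k<L}(B\Lambda)^k(B\Pi R+\Pi b).
\]
By Lemma \ref{lem:nb}, $\|(B\Lambda)^k\Pi\|\le C(\varrho\lambda_1)^k$. Choose $L$ with $(\varrho\lambda_1)^L\le\eps$. Split $R=R'+R''$, where $R'=R\mathbf 1_{\{|z|>\eps\}}$. By (F1), $\|R''\|\le M\eps\zeta$, and the average of $R'$ has norm at most $M\zeta^2$. Therefore $\tilde z:=\sum_{k<L}(B\Lambda)^kBR'$ satisfies
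\[
\|z-\tilde z\|\le C(\eps\zeta+\|b\|)+C_\eps\zeta^2\le C(\eps\zeta+\|b\|),
\]
provided $\delta_1$ is small in terms of $\eps$. At most $\kappa n\zeta^2/\eps^2$ directed edges have $|z_e|>\eps$. So the set $W$ of endpoints of edges in the support of $\tilde z$ satisfies $|W|\le C_\eps\zeta^2n$.

\emph{Step 2: Cutting to a forest.} Choose $\eps'>0$ so that this bound on $|W|$ gives $\eps'|W|\le\eps^2\zeta^2n$. If $\delta_1$ is small, then (G3), with parameter $\eps'$, applies to all subsets of $W$. Apply it to the union of those components of the graph induced on $W$ that contain a cycle. By (G1), there are at most $\eps'|W|$ such components when $n$ is large. Hence the graph induced on $W$ becomes a forest after at most $2\eps'|W|$ edges are deleted.

Let $z'$ equal $z$ on the directed edges of this forest, and zero elsewhere. On edges not induced by $W$ we have $z=z-\tilde z$. On deleted edges we have $|z|\le dM+|b|$. It follows that
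\[
\|z-z'\|\le C(\eps\zeta+\|b\|).
\]
Since $F$ is Lipschitz, $b':=z'-BF(z')$ also satisfies $\|b'\|\le C(\eps\zeta+\|b\|)$.

\emph{Step 3: Lifting to the tree.} Lift one component of the forest to $T^\kappa$ by a covering map. Copy $z'$ to the lifted edges, and extend it by zero. The residual of this function vanishes on edges whose tail is outside the lifted component. On every other edge it equals $b'$ at the image of that edge. Distinct components involve disjoint sets of tails. Applying Lemma \ref{lem:tree} to each component and summing the squares gives $\|z'\|\le C_1\|b'\|$. Thus $\zeta\le C(\eps\zeta+\|b\|)$, and we choose $\eps$ so that $C\eps\le1/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

For a configuration $\sigma$ on any $\kappa$-regular graph, define
\[
h^{(1)}_{v\to w}(x):=\sum_{v'\sim v,\ v'\ne w}u(x,\sigma_{v'}),\qquad h^{(r+1)}:=B\varphi_u(h^{(r)}).
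\]
These messages are bounded uniformly in $r$. Fix a directed edge $e=(v\to w)$ of $T^\kappa$, and let $T_e$ be the component of $v$ after $vw$ is removed. Let $\mathcal F_r$ be generated by all spins except those of the vertices of $T_e$ at distance less than $r$ from $v$. Under a Gibbs measure $\rho$ for $u$, the conditional law of $\sigma_v$ given $\mathcal F_r$ is
\begin{equation}\label{eq:qr}
q_r(x)\propto\exp\big(h_e^{(r)}(x)+u(x,\sigma_w)\big).
\end{equation}
The $\sigma$-fields $\mathcal F_r$ decrease, so $q_r$ is a reverse martingale. Its entries are bounded away from zero. Hence $q_r\to q_\infty$ and $h_e^{(r)}\to h_e^{(\infty)}$, almost surely and in $L^2(\rho)$.

\emph{Step 1: The limiting messages are close to $h_*$.} Let $q_*(x)\propto\exp(h_*(x)+u_*(x,\sigma_w))$. It is $\mathcal F_r$-measurable for every $r$, so Jensen's inequality gives
\begin{equation}\label{eq:usc}
\E_\rho\|q_\infty-q_*\|^2\le\E_\rho\|q_r-q_*\|^2 .
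\end{equation}
For fixed $r$, the right side, with $q_r$ defined by \eqref{eq:qr}, is a continuous function of $(\rho,u)$. We evaluate it at $(\rho^{\pi_*},u_*)$. By \eqref{eq:marg}, the conditional law of $\sigma_v$ given the spins of $T_e$ at distance $r$ from $v$ is proportional to $\exp(h_e^{(r)}+h_*/d)$. By non-reconstruction, it converges in probability to $\pi_*^o\propto\exp(h_*+h_*/d)$. So $h_e^{(r)}\to h_*$ in probability, and the right side of \eqref{eq:usc} tends to zero at this point as $r\to\infty$.

We may therefore fix a large $r$, and then choose $\cO$ and $\delta\le\delta_1$, so that the left side of \eqref{eq:usc} is as small as we wish for all $(\rho,u)$ in the statement. By \eqref{eq:qr}, we can ensure that
\[
\E_\rho|h_e^{(\infty)}-h_*|^2<\delta_1^2 .
\]

\emph{Step 2: The limiting messages are deterministic.} Since $\rho\in\M$, there are configurations $\sigma^n$ on $G_n^*$ with $U(G_n^*,\sigma^n)\to\rho$. Fix a large $r$, and compute $h^{(r)}$ from $\sigma^n$. Averages of local functions over directed edges converge to their $\rho$-expectations. In particular, $\|h^{(r)}-h_*\|\le\delta_1$ for large $n$. Applying Lemma \ref{lem:graph} and letting $n\to\infty$, we find
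\[
\E_\rho\big|h_e^{(r)}-\E_\rho h_e^{(r)}\big|^2\le C_2^2\,\E_\rho\big|h_e^{(r)}-h_e^{(r+1)}\big|^2 .
\]
The right side tends to zero as $r\to\infty$. So $h_e^{(\infty)}$ is almost surely a constant $\bar h$. By invariance, this constant is the same for all $e$, and $\bar h=d\varphi_u(\bar h)$.

\emph{Step 3: The edge marginal.} Given the spins at distance at least $r$ from the edge $vw$, the law of $(\sigma_v,\sigma_w)$ is proportional to $\exp(h^{(r)}_{v\to w}(x)+u(x,y)+h^{(r)}_{w\to v}(y))$. Letting $r\to\infty$ gives $\pi_\rho(x,y)\propto e^{\bar h(x)+u(x,y)+\bar h(y)}$. Hence $\pi_\rho^o\propto e^{\bar h+\varphi_u(\bar h)}=e^{\kappa\bar h/d}$. By \eqref{eq:upi}, $u_{\pi_\rho}-u$ is constant. \qed

\section{Following a path of splitting Gibbs measures}\label{sec:track}

\subsection{Admissible paths}

Let $(\pi_t)_{t\in[0,1]}$ be a continuous path of strictly non-reconstructible measures. Let $(u_t)$ be a continuous path of potentials with each $u_t-u_{\pi_t}$ constant, and let $K\ge0$. For $\pi\in\Ps$, set
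\[
W_t(\pi):=\frac\kappa2\Big(\ip{u_t}\pi-\frac K2\|\pi-\pi_t\|^2\Big),\qquad u_t[\pi]:=u_t-K(\pi-\pi_t).
\]
The gradient of $W_t$ at $\pi$ is $\frac\kappa2u_t[\pi]$.

\begin{definition}[Admissible path]
These data are \emph{admissible} if $t\mapsto u_t+K\pi_t$ is Lipschitz and the following conditions hold.
\begin{enumerate}
\item[(A1)] For each $t$, the measure $\pi_t$ is the unique maximizer of $\Sigma+W_t$ on $\Ps$. The maximum is denoted by $\Psi(t)$.
\item[(A2)] There is $\eta>0$ such that, for every $t$, the only positive $\pi$ with $\|\pi-\pi_t\|\le\eta$ for which $u_t[\pi]-u_\pi$ is constant is $\pi_t$.
\end{enumerate}
\end{definition}

Given $N$ and $\tau$, start the dynamics on $T^\kappa$ from $\rho(0)=\rho^{\pi_0}$, and define a schedule recursively by
\begin{equation}\label{eq:schedule}
u^{(j)}:=u_{j/N}[p(j\tau)],\qquad 0\le j<N .
\end{equation}
This schedule is deterministic. When $K=0$, it is simply $u^{(j)}=u_{j/N}$.

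\begin{proposition}[Slow dynamics follows an admissible path]\label{prop:track}
Consider an admissible path. Suppose that $\rho^{\pi_0}$ is modeled on $G_n^*$ by configurations whose entropy is at least $n\Sigma(\pi_0)-o(n)$. Let $N\to\infty$ with $N\tau\to\infty$ and $N\tau^2\to0$. Then, under the schedule \eqref{eq:schedule},
\[
\rho(T)\to\rho^{\pi_1}\qquad\text{and}\qquad Q(T)\to\Sigma(\pi_1)-\Sigma(\pi_0).
\]
\end{proposition}

To prove this we first put rigidity in a uniform form. Define
\[
\Delta_t(\rho):=\Psi(t)-f(\rho)-W_t(\pi_\rho).
\]
This function is jointly lower semicontinuous. By Theorem \ref{thm:ldp} and (A1), it is nonnegative and can vanish only at $\rho=\rho^{\pi_t}$.

\begin{lemma}[Uniform rigidity]\label{lem:uniform}
There is $\delta_0>0$ with the following property. For every $\eps>0$ there are $r$ and $A$ such that, for all $t\in[0,1]$ and all $\rho\in\M$ with $\Delta_t(\rho)\le\delta_0$,
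\[
\|\pi_\rho-\pi_t\|\le\eps+A\,D_r(\rho,u_t[\pi_\rho])^2 .
\]
\end{lemma}

\begin{proof}
We first claim that there is $\delta_0>0$ such that $\pi_\rho=\pi_t$ whenever $\rho\in\M$ is a Gibbs measure for $u_t[\pi_\rho]$ and $\Delta_t(\rho)\le\delta_0$. Otherwise there are counterexamples $(t_k,\rho_k)$ with $\Delta_{t_k}(\rho_k)\to0$. Along a subsequence, $t_k\to t$ and $\rho_k\to\rho^{\pi_t}$. Then $u_{t_k}[\pi_{\rho_k}]\to u_t$, which equals $u_{\pi_t}$ up to a constant. Proposition \ref{prop:rigid}, with $\pi_*=\pi_t$, shows that for large $k$ the measure $\pi_{\rho_k}$ is positive and $u_{t_k}[\pi_{\rho_k}]-u_{\pi_{\rho_k}}$ is constant. By (A2), $\pi_{\rho_k}=\pi_{t_k}$ for large $k$, a contradiction.

Now suppose that the lemma fails for this $\delta_0$ and some $\eps$. Take a counterexample for each choice $r=A=k$, and pass to a limit point $(t,\rho)$. Then $\rho\in\M$, $\Delta_t(\rho)\le\delta_0$ and $\|\pi_\rho-\pi_t\|\ge\eps$. Also $D_r(\rho,u_t[\pi_\rho])=0$ for every $r$, so $\rho$ is a Gibbs measure for $u_t[\pi_\rho]$. This contradicts the claim.
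\end{proof}

\subsection{Proof of Proposition \ref{prop:track}}

In this proof, $o(1)$ refers to $N\to\infty$ and is uniform in time. Put $t(s):=\lfloor s/\tau\rfloor/N$ and
\[
\cE(s):=\Psi(t(s))-W_{t(s)}(p(s))-\Sigma(\pi_0)-Q(s),\qquad 0\le s\le T .
\]
Note that $\cE(0)=0$. Run the dynamics on $G_n^*$ from the given configurations. Then $\rho(s)\in\M$ for all $s$. Lemma \ref{lem:clausius} and (G4) give, for every $r$,
\begin{equation}\label{eq:budget}
\Delta_{t(s)}(\rho(s))+2\int_0^sD_r(\rho(s'),u(s'))^2\,ds'\le\cE(s).
\end{equation}

\emph{Step 1: The growth of $\cE$.} During step $j$, the terms of first order in $p(s)-p(j\tau)$ cancel because of \eqref{eq:schedule}. By Lemma \ref{lem:local},
\[
\cE(s)-\cE(j\tau)=\frac{\kappa K}4\|p(s)-p(j\tau)\|^2\le C\tau^2,\qquad s\in[j\tau,(j+1)\tau).
\]
At time $j\tau$ the parameter changes from $t=(j-1)/N$ to $t'=j/N$. The function $W_{t'}-W_t$ is affine, with slope at most $C/N$. By (A1), $\Psi(t')-\Psi(t)\le(W_{t'}-W_t)(\pi_{t'})$. So the jump of $\cE$ is at most
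\[
\frac CN\|p(j\tau)-\pi_{t'}\|\le\frac CN\Big(\frac1\tau\int_{(j-1)\tau}^{j\tau}\|p(s)-\pi_{t(s)}\|\,ds+o(1)\Big).
\]
Here we used $\tau\to0$ and the uniform continuity of $t\mapsto\pi_t$. Summing over the steps and using $N\tau^2\to0$, we obtain
\begin{equation}\label{eq:growth}
\cE(s)\le o(1)+\frac CT\int_0^{j\tau}\|p(s')-\pi_{t(s')}\|\,ds'\qquad\text{whenever }\lfloor s/\tau\rfloor=j .
\end{equation}

\emph{Step 2: Induction over the steps.} Let $C$ be the constant in \eqref{eq:growth}. Fix $\eps>0$ with $C\eps\le\delta_0/2$, and take $r$ and $A$ from Lemma \ref{lem:uniform}. Suppose that $\cE\le\delta_0$ on $[0,j\tau)$, which is vacuous for $j=0$. By \eqref{eq:budget}, Lemma \ref{lem:uniform} applies at every time $s'<j\tau$. Since $\|u_{t(s')}[p(s')]-u(s')\|\le4K\tau$, it yields
\[
\|p(s')-\pi_{t(s')}\|\le\eps+2A\,D_r(\rho(s'),u(s'))^2+o(1).
\]
By \eqref{eq:budget} again, the integral of $D_r^2$ over $[0,j\tau)$ is at most $\delta_0/2$. Hence \eqref{eq:growth} gives
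\[
\cE(s)\le C\eps+\frac{CA\delta_0}T+o(1)\qquad\text{whenever }\lfloor s/\tau\rfloor=j .
\]
Since $T\to\infty$, the right side is below $\delta_0$ for large $N$, uniformly in $j$. The induction therefore continues up to $j=N$. As $\eps$ can be arbitrarily small, $\cE(T)\to0$.

By \eqref{eq:budget}, $\Delta_1(\rho(T))\to0$, so $\rho(T)\to\rho^{\pi_1}$ by compactness. The definition of $\cE(T)$ now gives $Q(T)\to\Sigma(\pi_1)-\Sigma(\pi_0)$. \qed

\subsection{A path to the product measure}

For $\pi\in\Ps$ and $s\in[0,1]$, let $\pi^{[s]}:=s\pi+(1-s)\pi^o\otimes\pi^o$.

\begin{lemma}[Existence of admissible paths]\label{lem:path}
If $\pi$ is non-reconstructible, then $\pi^{[s]}$ is strictly non-reconstructible for all $s<1$. Moreover, every Lipschitz path $(\pi_t)$ of strictly non-reconstructible measures is admissible with $u_t=u_{\pi_t}$ and $K$ large enough.
\end{lemma}

\begin{proof}
For $s<1$ the measure $\pi^{[s]}$ is positive, and $d\lambda(\pi^{[s]})^2=s^2d\lambda(\pi)^2<1$. To sample $\rho^{\pi^{[s]}}$, keep each edge with probability $s$ and run independent $\pi$-chains on the clusters. The percolation configuration is independent of $\sigma_o$. Given this configuration, the only relevant spins at distance $r$ are those in the cluster of the root. They are distributed, jointly with $\sigma_o$, as a subset of the spins at distance $r$ under $\rho^\pi$. So $\pi^{[s]}$ is non-reconstructible.

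For the second assertion, the path is a compact set of positive measures. The function $\Sigma$ is smooth near this set and bounded on $\Ps$. Hence there is $C$ such that, for all $t$ and all $\pi'\in\Ps$,
\[
\Sigma(\pi')-\Sigma(\pi_t)+\frac\kappa2\ip{u_{\pi_t}}{\pi'-\pi_t}\le C\|\pi'-\pi_t\|^2 .
\]
This gives (A1) for large $K$. Next, choose $\eta$ and $L$ so that $\pi'\mapsto u_{\pi'}$ is $L$-Lipschitz within distance $\eta$ of each $\pi_t$. If $u_t[\pi']-u_{\pi'}$ is constant and $\|\pi'-\pi_t\|\le\eta$, then taking the inner product with $\pi'-\pi_t$ gives $K\|\pi'-\pi_t\|^2\le L\|\pi'-\pi_t\|^2$. So (A2) holds for $K>L$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:sample}]
Choose $s<1$ so that $\rho^{\pi^{[s]}}$ lies in the interior of $\cO$ and $\Sigma(\pi^{[s]})>\Sigma(\pi)-\eps$. The path $\pi_t=\pi^{[st]}$ is admissible by Lemma \ref{lem:path}. On any $G_n\to T^\kappa$, i.i.d.\ spins model $\rho^{\pi_0}$ and have entropy $nH(\pi^o)=n\Sigma(\pi_0)$. By Proposition \ref{prop:track}, for large $N$ we have $\rho(T)\in\cO$ and $H(\pi^o)+Q(T)\ge\Sigma(\pi)-\eps$. Lemma \ref{lem:clausius}, applied to $G_n$, gives the entropy bound.
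\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $\mathsf N_n(\cO)$ be the number of $\sigma$ with $U(G_n,\sigma)\in\cO$. The probability that $X^n=\sigma$ is $\exp(n\sum_x\hat\sigma(x)\log\nu(x))$, where $\hat\sigma$ is the empirical law of the spins. So it suffices to prove both statements for $\frac1n\log\mathsf N_n(\cO)$, with $\Sigma(\pi)$ in place of $-J^\nu(\pi)$.

Let $\cO$ be open. The configuration $\sigma^n(T)$ of Theorem \ref{thm:sample} has empirical measure in $\cO$ with probability tending to one. Hence $H(\sigma^n(T))\le\log\mathsf N_n(\cO)+o(n)$, which proves \eqref{eq:lower}.

Now let $\pi$ be strictly non-reconstructible, and put $a:=\inf_\cO\limsup_n\frac1n\log\mathsf N_n(\cO)$. We must show that $a\le\Sigma(\pi)$. Along a subsequence, there are nonempty sets $\mathcal A_n\subset\X^{G_n}$ such that $\log|\mathcal A_n|\ge an-o(n)$ and $U(G_n,\cdot)\to\rho^\pi$ uniformly on $\mathcal A_n$.

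Consider the reversed path $\pi_t=\pi^{[1-t]}$, which is admissible by Lemma \ref{lem:path}. By Theorem \ref{thm:sample} and a diagonal argument, $\rho^\pi$ is modeled on $G_n^*$ with entropy at least $n\Sigma(\pi)-o(n)$. So Proposition \ref{prop:track} applies. It gives $p(T)^o\to\pi^o$ and $Q(T)\to H(\pi^o)-\Sigma(\pi)$.

Run the same schedule on $G_n$, starting from a uniform element of $\mathcal A_n$. This initial configuration models $\rho^\pi$. By subadditivity and concavity of entropy, $H(\sigma^n(T))\le nH(p(T)^o)+o(n)$. Lemma \ref{lem:clausius} therefore yields $a+Q(T)\le H(p(T)^o)$. Letting $N\to\infty$ gives $a\le\Sigma(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anneal}]
We check admissibility with $K=0$. For $\pi,\xi\in\Ps$, as $\eps\downarrow0$,
\[
\Sigma((1-\eps)\pi+\eps\xi)-\Sigma(\pi)=\eps\log\frac1\eps\Big(\frac\kappa2\,\xi(\{\pi=0\})-d\,\xi^o(\{\pi^o=0\})\Big)+O(\eps).
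\]
Suppose that $\pi$ is not positive. If $\pi^o$ has full support, the bracket is positive for every positive $\xi$. If $\pi^o(x)=0$, it equals $\frac12$ for $\xi=\frac12(\delta_x\otimes\pi^o+\pi^o\otimes\delta_x)$. Hence every maximizer $\pi$ of $\Sigma+W_t$ is positive. It is then a critical point, so $u_t-u_\pi$ is constant and $\pi=\pi_t$. This proves (A1), and also the continuity of $t\mapsto\pi_t$. Condition (A2) is immediate from uniqueness. By \eqref{eq:upi}, $\pi_0$ is the product measure with marginal proportional to $e^{\kappa a}$. The conclusions follow from Proposition \ref{prop:track} and Lemma \ref{lem:clausius}.

For the Potts model at inverse temperature $\beta'\ge0$, a fixed point $\ell$ of the cavity map satisfies $\ell(x)\propto(1-(1-e^{-\beta'})\ell(x))^d$. The right side is nonincreasing in $\ell(x)$, so $\ell$ is uniform and the TIS Gibbs measure is unique. If $\pi$ is its edge marginal, then the edge marginal at any smaller inverse temperature is $\pi^{[s]}$ for some $s<1$. The first part of Lemma \ref{lem:path} now verifies the hypotheses for every $\beta$ below the reconstruction threshold.
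\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

Random regular graphs converge to $T^\kappa$ in probability, hence almost surely along a further subsequence of any subsequence. So Theorems \ref{thm:sample} and \ref{thm:rate} apply to them, with conclusions holding in probability.

\begin{proof}[Proof of Corollary \ref{cor:random}]
(1) Let $\cO$ be open, and put $I(\rho):=-f(\rho)-\sum_x\pi^o_\rho(x)\log\nu(x)$. By Theorem \ref{thm:ldp} and uniqueness of the minimizer, $I>J^\nu(\pi)$ on the compact set $\{\rho\notin\cO:\kappa\ip g{\pi_\rho}\ge c\}$. By lower semicontinuity, there is $\eps>0$ such that $I\ge J^\nu(\pi)+3\eps$ on the corresponding set with $c-\delta$ in place of $c$, for all small $\delta$. By Theorem \ref{thm:ldp} and Markov's inequality, with high probability $U_n$ lies in the latter set with conditional probability at most $e^{-n(J^\nu(\pi)+2\eps)}$, given $G_n$. The conditioning event contains the event that $U_n$ lies in a suitable neighborhood of $\rho^\pi$. By \eqref{eq:lower}, with high probability its conditional probability is at least $e^{-n(J^\nu(\pi)+\eps)}$.

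(2) Let $\Psi:=\Sigma(\pi)+\frac\kappa2\ip u\pi$, and let $Z_n$ be the partition function. By Theorem \ref{thm:ldp} and Markov's inequality, with high probability $\log Z_n\le n\Psi+o(n)$. In the same way, configurations with empirical measure outside a given open neighborhood of $\rho^\pi$ have total weight at most $e^{n(\Psi-c')}$, for some $c'>0$. Next,
\[
0\le H(\mathrm{Law}(\sigma^n(T)\mid G_n)\,\|\,\Gamma_n)=\log Z_n-H(\sigma^n(T)\mid G_n)-n\Big(\frac\kappa2\ip u{p(T)}+o(1)\Big),
\]
where the entropy is computed for the realized graph. By Theorem \ref{thm:sample}, a suitable schedule makes the two subtracted terms add up to at least $n(\Psi-\eps/2)$. This gives the bound on the relative entropy. It also gives $\log Z_n\ge n\Psi-o(n)$, and hence the local limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:comb}]
(1) The hard-core chain of density $\alpha$ has $\pi(1,1)=0$ and $\pi(0,1)=\pi(1,0)=\alpha$. Its fugacity is $\alpha(1-\alpha)^{\kappa-1}/(1-2\alpha)^\kappa$. Bhatnagar, Sly and Tetali \cite{BST} prove non-reconstruction for fugacities below $(\log2-o(1))\log^2\kappa/(2\log\log\kappa)$. This includes the density
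\[
\alpha=(\log\kappa+\log\log\kappa-\log\log\log\kappa-C')/\kappa
\]
for a suitable constant $C'$. Apply Theorem \ref{thm:sample}, and keep the occupied vertices that have no occupied neighbor. If $\cO$ is small enough, this independent set has expected density at least $\alpha-1/\kappa-o(1)$ along every sequence of graphs whose girth tends to infinity. The claim follows with $C=C'+2$.

(2) Sly \cite{Sly09} proves that the uniform proper $q$-coloring chain is non-reconstructible when $d\le q(\log q+\log\log q+1-\log2-o(1))$. Since $1-\log2>0.306$, this holds for $q=\lceil\kappa/(\log\kappa+0.303)\rceil$ and large $\kappa$. With high probability the random graph satisfies the conclusion of (G3) with $\eps=1/4$ and some $\alpha>0$. By Theorem \ref{thm:sample}, a suitable schedule produces a coloring in which, with high probability, at most $\alpha n$ vertices lie on monochromatic edges. Every nonempty subset of these vertices induces a graph with a vertex of degree at most two. They can therefore be recolored greedily with three new colors. Finally, $q+3\le\kappa/(\log\kappa+0.3)$ for large $\kappa$.
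\end{proof}

\appendix

\section{Proof of the locality of the dynamics}\label{app:local}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Attach an independent uniform variable to each clock ring, and use it to perform the update. Trace the spin at $v$ at time $s$ backwards in time. For its history to reach distance $k$, there must be a self-avoiding path of length $k$ from $v$ whose first $k$ vertices ring in decreasing order of time. This has probability at most $(\kappa s)^k/k!$.

Consequently the dynamics on $T^\kappa$ is well defined and equivariant. Moreover, every local function of the configuration at time $s$ is approximated in $L^1$ by a function of the initial spins and clock data in a ball of fixed radius. The approximation is uniform over the graph and the initial configuration. Given $\sigma^n(0)$, the average of such a function over all vertices has variance $O(1/n)$. Its conditional mean is the integral of a local function against $U(G_n,\sigma^n(0))$, which converges in probability to the corresponding integral against $\rho(0)$. So $\sigma^n(s)$ models $\rho(s)$.

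Finally, an endpoint of a given edge rings between times $s$ and $s'$ with probability at most $2|s-s'|$. This gives the Lipschitz bound on $p$.
\end{proof}

\section{Proof of the bound on powers of $B$}\label{app:nb}

\begin{proof}[Proof of Lemma \ref{lem:nb}]
We may take $z$ to be scalar. Put $z_k=B^kz$ and $s_k(v)=\sum_{w\sim v}z_k(w\to v)$. Then
\begin{equation}\label{eq:nb}
z_{k+1}(v\to w)=s_k(v)-z_k(w\to v).
\end{equation}
Using \eqref{eq:nb} twice gives $s_{k+1}=\mathsf As_k-ds_{k-1}$ for $k\ge1$, where $\mathsf A$ is the adjacency operator. On the tree, $\|\mathsf A\|=2\sqrt d$. On $G_n^*$, each $s_k$ has sum zero, so (G2) applies.

Fix $\varrho_0\in(\sqrt d,\varrho)$. In both cases, for large $n$, the relevant spectrum of $\mathsf A$ lies in the set of real $a$ with $|a|\le\varrho_0+d/\varrho_0$. For such $a$, both roots of $X^2-aX+d$ have modulus at most $\varrho_0$. The spectral theorem then gives $\|s_k\|_2\le C(k+1)\varrho_0^k\|z\|_2$. By \eqref{eq:nb}, $\|z_{k+1}\|_2\le\sqrt\kappa\|s_k\|_2+\|z_k\|_2$. Summing over $k$ proves the lemma.
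\end{proof}

\end{document}
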